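\documentclass[12pt]{amsart}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{definition}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{exe}{Example}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\ke}{\underline{\kappa}}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1}}

\title[Sharp lower bounds for all Steklov eigenvalues]{Sharp lower bounds for all Steklov eigenvalues of convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
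In this article, we prove that among the bounded domains of $\R^n$ whose boundary has principal curvatures at least $1$, the unit ball is the only minimizer of each non-zero Steklov eigenvalue. For the first eigenvalue, this is due to Payne in the plane and to Xia and Xiong in higher dimensions. The same statement holds for each non-zero Laplace eigenvalue of the boundary. The Steklov estimate extends to arbitrary convex domains and to mixed problems whose Steklov boundary has any number of components, with the radii of enclosing balls in place of the radii of curvature. In a second part, we deduce a sharp comparison between the whole Steklov spectrum of a surface with curvature bounded below and that of a Euclidean or hyperbolic disk.
\end{abstract}

\maketitle

\section{Introduction}

We are interested in explicit geometric lower bounds for the Steklov eigenvalues $0=\sigma_0<\sigma_1\leq\sigma_2\leq\dots$ of a compact manifold with boundary. The model for such bounds is Payne's inequality \cite{Payne}: a convex plane domain whose boundary has curvature at least $\kappa>0$ satisfies $\sigma_1\geq\kappa$. Escobar \cite{Escobar1} extended it to surfaces of non-negative curvature, and Xia and Xiong \cite{XX} to manifolds of any dimension with non-negative sectional curvature. The version with non-negative Ricci curvature, conjectured in \cite{Escobar2}, was recently disproved \cite{GH,SWW}. If the boundary has $b\geq2$ components, local information near the boundary does not control $\sigma_1,\dots,\sigma_{b-1}$. Perrin \cite{Perrin} obtained computable bounds for these eigenvalues on surfaces from global quantities, by refining the Cheeger-type inequality of Jammes \cite{Jammes}. See \cite{HMP,CCH} for later developments.

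For higher eigenvalues, the known lower bounds are much less precise than Payne's. They involve isoperimetric constants which are hard to evaluate \cite{HM}, or factors measuring how star-shaped the domain is \cite{KS,BV}, or the Laplace spectrum of the boundary with an additive error depending on two-sided curvature bounds \cite{PS,CGH}. Xiong \cite{Xiong} proved the analog of Payne's inequality for the whole spectrum in the case of rotationally symmetric metrics with non-negative Ricci curvature, where variables can be separated. To our knowledge, no such result was known without symmetry, even for convex plane domains.

In this article, we prove Payne's inequality for all the eigenvalues of Euclidean domains of any dimension $n\geq2$. We write $\B$ for the unit ball of $\R^n$, $d_r$ for the dimension of the space of homogeneous harmonic polynomials of degree $r$ on $\R^n$, and $k_m=d_0+\dots+d_{m-1}$. The Steklov eigenvalues of $\B$ and the Laplace eigenvalues of $\Sp^{n-1}$, numbered from $0$, are
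\[
\sigma_k(\B)=m,\qquad \lambda_k(\Sp^{n-1})=m(m+n-2)\qquad\text{for }k_m\leq k<k_{m+1}.
\]

\begin{theorem}\label{thmA}
Let $\Omega\subset\R^n$ be a bounded domain with smooth boundary. Assume that the principal curvatures of $\partial\Omega$ are at least $\kappa>0$. For every $k\geq1$, we have
\[
\sigma_k(\Omega)\geq\kappa\,\sigma_k(\B)\qquad\text{and}\qquad\lambda_k(\partial\Omega)\geq\kappa^2\lambda_k(\Sp^{n-1}).
\]
Equality holds in one of these inequalities for some $k\geq1$ if and only if $\Omega$ is a ball of radius $1/\kappa$.
\end{theorem}

For $k\leq n$, the first inequality follows from \cite{Payne,XX} and the second one from the theorem of Lichnerowicz. The second inequality is an instance of the spectral comparison with the round sphere which was conjectured under a lower Ricci bound by Colding and Minicozzi and by E.~Milman (see \cite{Milman,AHZ}). This conjecture holds for two-dimensional spheres \cite{LWX,AHZ}, which covers $n=3$, and fails in general for spheres of dimension at least four \cite{Aryan}. We believe that the second inequality is new for $n\geq4$.

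The Steklov estimate has a version for all convex domains, in which curvature is replaced by a global quantity that also appears in the study of curvature flows \cite{ALM}.

\begin{definition}
Let $\Omega\subset\R^n$ be a bounded convex domain and let $p\in\partial\Omega$. The enclosing curvature of $\Omega$ at $p$ is
\[
\ke(p):=\sup\{1/R:\ \Omega\subset B(c,R)\text{ and }p\in\partial B(c,R)\text{ for some }c\in\R^n\},
\]
with $\ke(p):=0$ if there is no such ball.
\end{definition}

Given a density $\rho\geq0$ on $\partial\Omega$, we write $\sigma_k(\Omega,\rho)$ for the eigenvalues of the Steklov problem with boundary condition $\partial_\nu u=\sigma\rho u$. Given a non-empty open subset $\Sigma$ of $\partial\Omega$, we write $\sigma_k^N(\Omega,\Sigma)$ for those of the mixed problem with the Steklov condition on $\Sigma$ and the Neumann condition elsewhere.

\begin{theorem}\label{thmB}
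Let $\Omega\subset\R^n$ be a bounded convex domain and let $\rho$ be a measurable function on $\partial\Omega$, not almost everywhere zero, such that $0\leq\rho\leq\ke$. For every $k\geq1$, we have
\[
\sigma_k(\Omega,\rho)\geq\sigma_k(\B).
\]
In particular, if $\ke\geq\kappa>0$ on $\Sigma$, then $\sigma_k^N(\Omega,\Sigma)\geq\kappa\,\sigma_k(\B)$.
\end{theorem}

For instance, $\Omega$ can be the intersection of a ball with any open convex set, and $\Sigma$ the spherical part of its boundary. The set $\Sigma$ can then have any number of components. Neither this number nor the volume enters the estimate, which includes the low eigenvalues. Example \ref{exStad} shows that Theorem \ref{thmB} remains sharp with two components at an arbitrary distance, and that $\ke$ cannot be replaced by the smallest principal curvature.

In a second part, we consider Riemannian surfaces.

\begin{theorem}\label{thmC}
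Let $(M,g)$ be a compact connected surface with non-empty smooth boundary. Assume that the Gaussian curvature satisfies $K\geq-\alpha^2$ and that the geodesic curvature of $\partial M$ satisfies $k_g\geq\kappa$, where $\kappa>\alpha\geq0$. For every $k\geq1$, we have
\[
\sigma_k(M)\geq\Big\lceil\frac k2\Big\rceil\sqrt{\kappa^2-\alpha^2}.
\]
Equality holds for some $k\geq1$ if and only if $M$ is isometric to the disk with boundary curvature $\kappa$ in the plane of constant curvature $-\alpha^2$.
\end{theorem}

The case $\alpha=0$, $k=1$ is the theorem of Escobar \cite{Escobar1}. Lower bounds for $\sigma_1$ which allow negative curvature can be found in \cite{CS,LY}.

The proofs rest on a sequence of auxiliary eigenvalue problems, one for the derivatives of each order $r$ of harmonic functions. The problem of order $0$ is the Steklov problem. We show that the counting functions of these problems satisfy
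\[
N_r(\lambda)\leq d_r+N_{r+1}(\lambda-1).
\]
For Theorem \ref{thmA}, the weights in these problems are the powers of the function introduced by Xia and Xiong, and the step $r=0$ is a reformulation of their integral inequality. Inductions of this kind go back to the factorization method for ordinary differential equations \cite{IH}, and the duality argument we use is that of H\"ormander \cite{Hormander}, in a form close to \cite{CFM}. The difficulty for $r\geq1$ is that we have to stay among derivatives of harmonic functions in order to get the multiplicities $d_r$. We achieve this by a penalization. It is controlled by an algebraic inequality (Lemma \ref{lemAlg}), whose role is similar to that of the $\delta$-estimate in the theory of overdetermined systems \cite{Spencer}.

Section \ref{sec2} introduces the auxiliary problems and proves the inequality between their counting functions. Section \ref{sec3} contains the proofs of the theorems. Its first part treats convex domains, starting from a more general statement, and its second part treats surfaces.

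\section{Reilly-type estimates and weighted problems}\label{sec2}

\subsection{Steklov eigenvalues with a density}

Let $\Omega\subset\R^n$ be a bounded convex domain. We denote by $dA$ the area measure of $\partial\Omega$ and by $\nu$ the outward unit normal, which exists almost everywhere. For a bounded measurable density $\rho\geq0$, not almost everywhere zero, the eigenvalues of
\[
\begin{cases}
\Delta u=0&\text{in }\Omega,\\
\partial_\nu u=\sigma\rho u&\text{on }\partial\Omega
\end{cases}
\]
are given by
\begin{equation}\label{minmax}
\sigma_k(\Omega,\rho)=\inf_E\sup_{0\neq u\in E}\frac{\int_\Omega|\nabla u|^2dx}{\int_{\partial\Omega}u^2\rho\,dA}.
\end{equation}
Here $E$ runs through the subspaces of $H^1(\Omega)$ of dimension $k+1$, and the quotient is $+\infty$ when its denominator vanishes. These eigenvalues are non-increasing in $\rho$. The choices $\rho=1$ and $\rho=1_\Sigma$ give $\sigma_k(\Omega)$ and $\sigma_k^N(\Omega,\Sigma)$.

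We will obtain the boundary measure as a limit of interior measures. We place the origin in $\Omega$.

\begin{definition}
A function $V:\Omega\to(0,\infty)$ is admissible if $V+\frac12|x|^2$ is concave. For such a function, for $a>0$ and for almost every $p\in\partial\Omega$, we set
\[
F_a:=\frac{V^{a-1}}{\Gamma(a)},\qquad\rho_V(p):=\langle p,\nu(p)\rangle\lim_{s\to0^+}\frac{s}{V((1-s)p)}.
\]
\end{definition}

An admissible function is concave, continuous and bounded. Since it is positive, $s/V((1-s)p)$ is a non-decreasing function of $s\in(0,1]$, with values in $(0,1/V(0)]$. Hence $\rho_V$ is well defined and bounded. If $\partial\Omega$ is smooth and $V$ is smooth near $\partial\Omega$ and vanishes on it, then $\rho_V=1/|\nabla V|$.

\begin{lemma}\label{lemLim}
For every continuous function $\phi$ on $\overline\Omega$, we have
\[
\lim_{a\to0^+}\int_\Omega\phi F_a\,dx=\int_{\partial\Omega}\phi\rho_V\,dA.
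\]
\end{lemma}

\begin{proof}
In the coordinates $x=(1-s)p$, the integral on the left is
\[
\int_{\partial\Omega}\langle p,\nu\rangle\int_0^1\phi((1-s)p)(1-s)^{n-1}\Big(\frac{s}{V((1-s)p)}\Big)^{1-a}\frac{s^{a-1}}{\Gamma(a)}\,ds\,dA(p).
\]
As $a\to0$, the measure $s^{a-1}ds/\Gamma(a)$ on $(0,1)$ concentrates at $0$ and its mass tends to $1$. Moreover $z^{1-a}\to z$ uniformly on $[0,1/V(0)]$. We conclude by dominated convergence on $\partial\Omega$.
\end{proof}

\subsection{Reilly-type estimates}

The next lemma is a version for vector fields of the weighted Reilly inequality which underlies the dimensional Brascamp--Lieb inequalities of \cite{Nguyen,KM}.

\begin{lemma}\label{lemReilly}
Let $D\subset\R^n$ be a smooth bounded convex domain and let $V$ be a smooth positive function on $\overline D$ with $\nabla^2V\leq-I$. Let $a>0$, let $Y$ be a smooth vector field on $\overline D$ which is tangent to $\partial D$, and define $f$ by $F_af=-\dv(F_{a+1}Y)$. We have
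\[
\int_DF_{a+1}|Y|^2+\int_DF_{a+2}\Big(\sum_{i,j}\partial_iY_j\,\partial_jY_i+\frac1a(\dv Y)^2\Big)\leq\int_DF_af^2.
\]
\end{lemma}

\begin{proof}
We use the relations $\nabla F_{a+1}=F_a\nabla V$ and $VF_a=aF_{a+1}$. With $y=\langle\nabla V,Y\rangle$ and $z=\dv Y$, we have $f=-y-Vz/a$, so
\[
F_af^2=F_ay^2+2F_{a+1}yz+\Big(1+\frac1a\Big)F_{a+2}z^2.
\]
The vector field $\Xi=F_{a+2}(\nabla_YY-zY)-F_{a+1}yY$ satisfies
\begin{align*}
\dv\Xi&=F_{a+2}\Big(\sum_{i,j}\partial_iY_j\,\partial_jY_i-z^2\Big)-2F_{a+1}yz-F_ay^2-F_{a+1}\nabla^2V(Y,Y)\\
&=F_{a+2}\Big(\sum_{i,j}\partial_iY_j\,\partial_jY_i+\frac{z^2}a\Big)-F_{a+1}\nabla^2V(Y,Y)-F_af^2.
\end{align*}
On $\partial D$, convexity gives $\langle\Xi,\nu\rangle=-F_{a+2}\langle Y,\nabla_Y\nu\rangle\leq0$. The lemma follows from the divergence theorem.
\end{proof}

The second integrand in Lemma \ref{lemReilly} has no sign in general. We now show that it has one, after summation over the components, for the tensor fields that we will use.

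Let $\HH_r\subset(\R^n)^{\otimes r}$ be the space of symmetric trace-free tensors of order $r$, with the induced scalar product. Thus $\HH_0=\R$, $\HH_1=\R^n$ and $\dim\HH_r=d_r$. For a fixed $r$, we write the elements of $\R^n\otimes\HH_r$ and of $\R^n\otimes\R^n\otimes\HH_r$ as families $(Y_j)$ and $(G_{ij})$ of elements of $\HH_r$. We consider the orthogonal projections
\begin{align*}
\Pi&:\R^n\otimes\HH_r\to\HH_{r+1},\\
Q=I\otimes\Pi&:\R^n\otimes\R^n\otimes\HH_r\to\R^n\otimes\HH_{r+1},\\
P&:\R^n\otimes\R^n\otimes\HH_r\to\HH_{r+2},
\end{align*}
and we set
\[
(\tau G)_{ij}=G_{ji},\qquad\tr G=\sum_iG_{ii},\qquad q_a(G)=\langle G,\tau G\rangle+\frac1a|\tr G|^2.
\]

\begin{lemma}\label{lemAlg}
Let $r\geq1$. There exists $t_0$, depending only on $n$ and $r$, such that for all $t\geq t_0$ and all $H\in\R^n\otimes\R^n\otimes\HH_r$ with $\tau H=H$, we have
\[
q_r\big(QH+t(H-QH)\big)\geq|PH|^2.
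\]
\end{lemma}

\begin{proof}
We split the space into three invariant parts and treat them separately.

\step{Step 1: commutation relations.}
We identify $h\in\HH_l$ with the harmonic polynomial $h(y,\dots,y)/\sqrt{l!}$. The scalar product becomes the Fischer product, for which the adjoint of $\partial/\partial y_i$ on the space of all polynomials is the multiplication by $y_i$. The orthogonal complement of the harmonic polynomials therefore consists of the multiples of $|y|^2$. Let $J_i$ be the restriction of $\partial/\partial y_i$ to harmonic polynomials. Its adjoint sends $h\in\HH_l$ to the harmonic part of $y_ih$, that is
\[
J_i^*h=y_ih-\frac{\epsilon_l}2|y|^2J_ih,\qquad\epsilon_0=0,\quad\epsilon_l=\frac2{n+2l-2}\ \text{ for }l\geq1.
\]
The $J_i$ commute and $\sum_iJ_i^2=0$, and the same holds for their adjoints. On $\HH_l$ we have $\sum_iJ_i^*J_i=l$. By differentiating the formula for $J_j^*h$ and taking harmonic parts, we obtain
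\begin{equation}\label{comm}
J_iJ_j^*=\delta_{ij}+J_j^*J_i-\epsilon_lJ_i^*J_j\qquad\text{on }\HH_l.
\end{equation}
In particular $\sum_iJ_iJ_i^*=n+l-l\epsilon_l>0$ on $\HH_l$. Finally, the subspace $\HH_{r+1}$ of $\R^n\otimes\HH_r$ consists of the families $(J_jh)$ with $h\in\HH_{r+1}$, so that
\begin{equation}\label{formQ}
(QG)_{ij}=\frac1{r+1}J_j\sum_kJ_k^*G_{ik}.
\end{equation}

\step{Step 2: the decomposition.}
For $w\in\HH_r$, we define
\[
(X_0w)_{ij}=\delta_{ij}w,\qquad(X_1w)_{ij}=J_i^*J_jw,\qquad X_2w=\tau X_1w.
\]
Let $\UU$ be the space of all $G=X_0w_0+X_1w_1+X_2w_2$ with $w_0,w_1,w_2\in\HH_r$. For such a $G$, we have
\begin{equation}\label{contr}
\sum_kJ_k^*G_{ik}=J_i^*(w_0+rw_1).
\end{equation}
By \eqref{comm}, \eqref{formQ} and \eqref{contr}, the space $\UU$ is invariant under $Q$. It is also invariant under $\tau$. It is orthogonal to $\HH_{r+2}$, whose elements are the families $(J_iJ_jh)$ and are fixed by $Q$ and $\tau$. Since $Q$ and $\tau$ are self-adjoint, we obtain an orthogonal decomposition
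\begin{equation}\label{decomp}
\R^n\otimes\R^n\otimes\HH_r=\HH_{r+2}\oplus\UU\oplus\UU'
\end{equation}
which is invariant under both. As $\tr=X_0^*$ vanishes on $\HH_{r+2}\oplus\UU'$, the decomposition is also orthogonal for $q_r$.

\step{Step 3: $q_r(H-QH)>0$ if $0\neq H=\tau H\in\UU'$.}
Let $X=QH\in\UU'$. This tensor is symmetric and trace-free in its last $r+1$ indices and $\tr X=0$, so all its contractions vanish. Hence its total symmetrization $\Sym X$ belongs to $\HH_{r+2}$, and
\[
0=(r+2)\langle X,\Sym X\rangle=|X|^2+(r+1)\langle X,\tau X\rangle.
\]
Using $\langle H,\tau X\rangle=\langle H,X\rangle=|X|^2$, we get
\[
q_r(H-X)=|H|^2-2|X|^2+\langle X,\tau X\rangle=|H-X-\tau X|^2+\frac{|X|^2}{r+1}>0.
\]

\step{Step 4: $q_r(H-QH)>0$ if $0\neq H=\tau H\in\UU$.}
We write $G=H-QH=X_0w_0+X_1w_1+X_2w_2$. Since $QG=0$, formulas \eqref{formQ} and \eqref{contr} give $J_i^*(w_0+rw_1)=0$ for all $i$, and thus $w_0=-rw_1$. Let $\theta=1-(r-1)\epsilon_{r-1}$, which is non-negative because $n\geq2$. From \eqref{comm} on $\HH_{r-1}$, we obtain
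\begin{gather*}
X_0^*X_0=n,\qquad X_0^*X_1=X_0^*X_2=r,\\
X_1^*X_1=X_2^*X_2=\sum_{i,j}J_j^*J_iJ_i^*J_j=r(n+r-2+\theta),\\
X_2^*X_1=\sum_{i,j}J_i^*J_jJ_i^*J_j=r-\epsilon_{r-1}r(r-1)=r\theta.
\end{gather*}
Since $\tau G=X_0w_0+X_2w_1+X_1w_2$ and $w_0=-rw_1$, it follows that
\begin{align*}
\langle G,\tau G\rangle&=r\big((n-2)r|w_1|^2+2(n-2)\langle w_1,w_2\rangle+\theta|w_1+w_2|^2\big),\\
\tr G&=r\big(w_2-(n-1)w_1\big).
\end{align*}
Therefore
\[
q_r(G)=r\big(|w_1-w_2|^2+(n-2)(n+r)|w_1|^2+\theta|w_1+w_2|^2\big)\geq0.
\]
Suppose that $q_r(G)=0$. Then $w_1=w_2$, so $\tau G=G$ and $|G|^2\leq q_r(G)=0$. Hence $H=QH=\tau H$. This tensor is totally symmetric, and it is trace-free because $r+1\geq2$. We get $H\in\HH_{r+2}\cap\UU=\{0\}$, a contradiction.

\step{Step 5: conclusion.}
The components of $H$ in \eqref{decomp} are fixed by $\tau$, and by Step 2 it is enough to prove the inequality for each of them. On $\HH_{r+2}$ it is an equality. On the $\tau$-invariant elements of $\UU$ or of $\UU'$, the quadratic form $t^{-2}q_r(QH+t(H-QH))$ converges to the positive definite form $q_r(H-QH)$ as $t\to\infty$. It is thus non-negative for large $t$, while $PH=0$.
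\end{proof}

\subsection{Weighted problems for harmonic fields}

We fix an admissible function $V$ on $\Omega$ such that $\rho_V$ is not almost everywhere zero. For tensor fields $S$ and $S'$ of the same order, we set
\[
\langle S,S'\rangle_0=\int_{\partial\Omega}\langle S,S'\rangle\rho_V\,dA,\qquad\langle S,S'\rangle_r=\int_\Omega\langle S,S'\rangle F_r\,dx\quad(r\geq1),
\]
and we write $\|S\|_r^2=\langle S,S\rangle_r$. Note that $F_1=1$ and $F_2=V$. The gradient of a field $S:\Omega\to\HH_r$ is the field $\nabla S=(\partial_jS)$, with values in $\R^n\otimes\HH_r$.

\begin{definition}
For $r\geq1$, a harmonic field of order $r$ is a smooth map $S:\Omega\to\HH_r$ such that $\nabla S$ takes its values in $\HH_{r+1}$. We let $\DD_r$ be the space of harmonic fields of order $r$ such that $\|S\|_r$ and $\|\nabla S\|_{r+1}$ are finite. We also set $\DD_0=C^\infty(\overline\Omega)$.
\end{definition}

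The basic example is $S=\nabla^ru$ with $u$ harmonic. For $r\geq1$, the condition on $\nabla S$ means that $\partial_iS_{jL}=\partial_jS_{iL}$ and $\sum_i\partial_iS_{iL}=0$ for every multi-index $L$ of length $r-1$. These equations imply $\Delta S=0$, so their distributional solutions are smooth. It follows that the quadratic form $\|\nabla S\|_{r+1}^2$ with domain $\DD_r$ is closed with respect to $\|\cdot\|_r$. It defines a non-negative self-adjoint operator on the closure of $\DD_r$ in $L^2(F_r\,dx)$.

For $r\geq1$ and $\lambda\in\R$, let $E_r(\lambda)\subset\DD_r$ be the spectral subspace of this operator for the interval $(-\infty,\lambda]$, and let $N_r(\lambda)$ be its dimension. Thus $E_r(\lambda)=\{0\}$ for $\lambda<0$, and $E_r(0)$ is the space of constant fields, of dimension $d_r$. By the spectral theorem, every $T\in\DD_r$ can be written as $T'+T''$, where $T'\in E_r(\lambda)$ and $T''\in\DD_r$ is orthogonal to $E_r(\lambda)$ both for the scalar product and for the quadratic form. Moreover,
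\begin{equation}\label{spec}
\|\nabla T'\|_{r+1}^2\leq\lambda\|T'\|_r^2,\qquad\|\nabla T''\|_{r+1}^2>\lambda\|T''\|_r^2\ \text{ if }T''\neq0.
\end{equation}

The following proposition is the main step of the article.

\begin{prop}\label{propKey}
Let $r\geq0$ and let $S\in\DD_r$ be orthogonal to the constant fields for $\langle\cdot,\cdot\rangle_r$. There exists a measurable field $Y:\Omega\to\R^n\otimes\HH_r$ such that $T=\Pi Y$ belongs to $\DD_{r+1}$,
\begin{equation}\label{key1}
\|Y\|_{r+1}^2+\|\nabla T\|_{r+2}^2\leq\|S\|_r^2,
\end{equation}
and such that for $\phi=S$ and for all $\phi\in C^\infty(\overline\Omega,\HH_r)$,
\begin{equation}\label{key2}
\langle Y,\nabla\phi\rangle_{r+1}=\langle S,\phi\rangle_r.
\end{equation}
\end{prop}

\begin{proof}
We call test fields the field $S$ and the elements of $C^\infty(\overline\Omega,\HH_r)$.

\step{Step 1: smooth approximation.}
For an integer $t\geq2$, let $a_t=r$ if $r\geq1$ and $a_t=1/t$ if $r=0$. We choose smooth convex domains $D_t$ with $\overline{D_t}\subset\Omega$, which exhaust $\Omega$ and satisfy $\int_{\Omega\setminus D_t}F_{a_t}\leq1/t$. By mollifying $V$, we obtain a smooth positive function $V_t$ on $\overline{D_t}$ with $\nabla^2V_t\leq-I$. For $i=0,1,2$, we set
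\[
\omega_{t,i}=\frac{V_t^{a_t+i-1}}{\Gamma(a_t+i)}\ \text{ on }D_t,\qquad\omega_{t,i}=0\ \text{ on }\Omega\setminus D_t.
\]
We take $V_t$ so close to $V$ that $|\omega_{t,i}/F_{a_t+i}-1|\leq1/t$ on $D_t$. As $t\to\infty$, the weights $\omega_{t,1}$ and $\omega_{t,2}$ converge to $F_{r+1}$ and $F_{r+2}$ locally uniformly in $\Omega$, and $\omega_{t,1}\leq CF_{r+1}$ with $C$ independent of $t$. For any two test fields, we have
\begin{equation}\label{conv0}
\int_\Omega\omega_{t,0}\langle\phi,\phi'\rangle\to\langle\phi,\phi'\rangle_r.
\end{equation}
This follows from dominated convergence if $r\geq1$ and from Lemma \ref{lemLim} if $r=0$. In particular, the mean value $c_t\in\HH_r$ of $S$ for the weight $\omega_{t,0}$ tends to zero.

\step{Step 2: a penalized Neumann problem.}
The endomorphism $M_t=\Pi+t(I-\Pi)$ of $\R^n\otimes\HH_r$ is symmetric and positive definite. By the Lax--Milgram theorem, there exists $Z^t\in H^1(D_t,\HH_r)$ such that $Y^t=M_t\nabla Z^t$ satisfies
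\begin{equation}\label{weak}
\int_{D_t}\omega_{t,1}\langle Y^t,\nabla\phi\rangle=\int_{D_t}\omega_{t,0}\langle S-c_t,\phi\rangle\qquad\text{for all }\phi\in H^1(D_t,\HH_r).
\end{equation}
This is the Neumann problem for a coercive elliptic system with smooth data on a smooth domain, so $Z^t$ is smooth on $\overline{D_t}$ (see \cite{McLean}, Chapter 4). Thus
\[
-\sum_j\partial_j(\omega_{t,1}Y_j^t)=\omega_{t,0}(S-c_t)\ \text{ in }D_t,\qquad\sum_j\nu_jY_j^t=0\ \text{ on }\partial D_t.
\]
The components of $Y^t$ in an orthonormal basis of $\HH_r$ are vector fields tangent to $\partial D_t$. We apply Lemma \ref{lemReilly} to each of them, with $V_t$ and $a_t$, and we add the results. With $(\nabla Y^t)_{ij}=\partial_iY_j^t$, we obtain
\begin{equation}\label{est}
\int_{D_t}\omega_{t,1}|Y^t|^2+\int_{D_t}\omega_{t,2}\,q_{a_t}(\nabla Y^t)\leq\int_{D_t}\omega_{t,0}|S-c_t|^2=\|S\|_r^2+o(1).
\end{equation}
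The tensor $H=\nabla^2Z^t$ is fixed by $\tau$, and $\nabla Y^t=QH+t(H-QH)$. If $r\geq1$ and $t$ is large, Lemma \ref{lemAlg} gives
\begin{equation}\label{point}
q_{a_t}(\nabla Y^t)\geq|P\nabla^2Z^t|^2.
\end{equation}
If $r=0$, then $\Pi=I$ and $q_{a_t}(\nabla Y^t)=|\nabla^2Z^t|^2+t(\Delta Z^t)^2$. In this case \eqref{point} also holds, and \eqref{est} shows in addition that $\Delta Z^t\to0$ in $L^2_{\mathrm{loc}}(\Omega)$.

\step{Step 3: passage to the limit.}
By \eqref{est} and \eqref{point}, a subsequence of $\omega_{t,1}^{1/2}Y^t$, extended by zero, converges weakly in $L^2(\Omega)$. We write its limit as $F_{r+1}^{1/2}Y$. For a test field $\phi$, the fields $\omega_{t,1}^{1/2}\nabla\phi$ converge strongly to $F_{r+1}^{1/2}\nabla\phi$ by dominated convergence. Hence \eqref{key2} follows from \eqref{weak} and \eqref{conv0}.

Along the subsequence, $Y^t\to Y$ weakly in $L^2_{\mathrm{loc}}(\Omega)$, and therefore
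\[
\nabla Z^t=\Pi Y^t+\frac1t(I-\Pi)Y^t\to\Pi Y=T\qquad\text{weakly in }L^2_{\mathrm{loc}}(\Omega).
\]
The distribution $\nabla T$ is a limit of Hessians, so it is symmetric in its first two indices. It is symmetric in its last $r+1$ indices because $T$ takes its values in $\HH_{r+1}$. It is thus totally symmetric. It is also trace-free: for $r\geq1$ because $T$ is trace-free, and for $r=0$ because $\Delta Z^t\to0$. Hence $T$ is a harmonic field of order $r+1$.

Finally, $P\nabla^2Z^t$ is bounded in $L^2_{\mathrm{loc}}(\Omega)$ and converges as a distribution to $P\nabla T=\nabla T$. By weak lower semicontinuity, \eqref{est} and \eqref{point} show that the integral of $F_{r+1}|Y|^2+F_{r+2}|\nabla T|^2$ over any compact subset of $\Omega$ is at most $\|S\|_r^2$. This proves \eqref{key1}, and in particular $T\in\DD_{r+1}$.
\end{proof}

\begin{prop}\label{propCount}
Let $r\geq0$ and $\lambda>0$, and let $S\in\DD_r$ satisfy $\|S\|_r\neq0$. Assume that $S$ is orthogonal to the constant fields for $\langle\cdot,\cdot\rangle_r$ and that $\nabla S$ is orthogonal to $E_{r+1}(\lambda-1)$ for $\langle\cdot,\cdot\rangle_{r+1}$. Then
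\begin{equation}\label{gap}
\|\nabla S\|_{r+1}^2>\lambda\|S\|_r^2.
\end{equation}
Consequently, for all $r\geq1$ and $\lambda\in\R$, we have
\begin{equation}\label{ladder}
N_r(\lambda)\leq d_r+N_{r+1}(\lambda-1).
\end{equation}
\end{prop}

\begin{proof}
We take $Y$ and $T$ from Proposition \ref{propKey}, and we decompose $T=T'+T''$ with respect to $E_{r+1}(\lambda-1)$. Since $\nabla S$ takes its values in $\HH_{r+1}$, \eqref{key2} gives
\[
\|S\|_r^2=\langle Y,\nabla S\rangle_{r+1}=\langle T'',\nabla S\rangle_{r+1}\leq\|T''\|_{r+1}\|\nabla S\|_{r+1}.
\]
In particular $T''\neq0$. By \eqref{spec} and \eqref{key1},
\[
\lambda\|T''\|_{r+1}^2<\|T''\|_{r+1}^2+\|\nabla T''\|_{r+2}^2\leq\|T\|_{r+1}^2+\|\nabla T\|_{r+2}^2\leq\|S\|_r^2.
\]
These two inequalities imply \eqref{gap}.

Inequality \eqref{ladder} is clear for $\lambda\leq0$. If it failed for some $\lambda>0$, a non-zero element of $E_r(\lambda)$ would satisfy the $d_r+N_{r+1}(\lambda-1)$ linear conditions of the statement, and \eqref{gap} would contradict \eqref{spec}.
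\end{proof}

\section{Sharp estimates for Steklov eigenvalues}\label{sec3}

\subsection{Lower bounds for $\sigma_k$ of convex domains}

We begin with a statement for an arbitrary admissible function. Theorem \ref{thmB} corresponds to a particular choice of this function.

\begin{theorem}\label{thmV}
Let $V$ be an admissible function on a bounded convex domain $\Omega\subset\R^n$, such that $\rho_V$ is not almost everywhere zero. For every $k\geq1$, we have
\[
\sigma_k(\Omega,\rho_V)\geq\sigma_k(\B).
\]
\end{theorem}

\begin{proof}
Let $m=\sigma_k(\B)$, so that $k\geq k_m$, and let $0<\lambda<m$. Since $N_m(\lambda-m)=0$, repeated use of \eqref{ladder} gives
\[
1+N_1(\lambda-1)\leq d_0+d_1+\dots+d_{m-1}=k_m.
\]
Let $W$ be the space of all $u\in H^1(\Omega)$ such that $\langle u,1\rangle_0=0$ and $\nabla u$ is orthogonal to $E_1(\lambda-1)$. It is a closed subspace of codimension at most $k_m$. As $\DD_0$ is dense in $H^1(\Omega)$, the space $W\cap\DD_0$ is dense in $W$. Hence Proposition \ref{propCount} with $r=0$ gives
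\[
\int_\Omega|\nabla u|^2dx\geq\lambda\int_{\partial\Omega}u^2\rho_V\,dA\qquad\text{for all }u\in W.
\]
Every subspace of $H^1(\Omega)$ of dimension $k+1$ contains a non-zero element of $W$, so $\sigma_k(\Omega,\rho_V)\geq\lambda$ by \eqref{minmax}. We let $\lambda$ tend to $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
For $x\in\Omega$, we define
\[
V(x)=\inf\Big\{\frac12\big(R^2-|x-c|^2\big):\ \Omega\subset B(c,R)\Big\}.
\]
The function $V+\frac12|x|^2$ is an infimum of affine functions. Every ball in this definition satisfies $R-|x-c|\geq d(x,\partial\Omega)$, so $V(x)\geq\frac12d(x,\partial\Omega)^2>0$. Thus $V$ is admissible.

Let $p$ be a boundary point at which $\nu$ exists, and let $B(c,R)$ be a ball containing $\Omega$ with $p$ on its boundary. Then $c=p-R\nu(p)$ and
\[
V((1-s)p)\leq\frac12\big(R^2-|R\nu(p)-sp|^2\big)\leq sR\langle p,\nu(p)\rangle.
\]
This gives $\rho_V(p)\geq1/R$. Hence $\rho_V\geq\ke\geq\rho$ almost everywhere, and Theorem \ref{thmV} gives $\sigma_k(\Omega,\rho)\geq\sigma_k(\Omega,\rho_V)\geq\sigma_k(\B)$. For the mixed problem, we take $\rho=\kappa1_\Sigma$.
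\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
By scaling, we can assume that $\kappa=1$. A unit ball gives equality for all $k$. We assume that $\Omega$ is not a unit ball and we show that both inequalities hold strictly.

\step{Step 1: the choice of $V$.}
The domain $\Omega$ is convex. By Blaschke's rolling theorem (see \cite{Schneider}, Section 3.2), it is contained in the unit ball with center $c_p=p-\nu(p)$ for every $p\in\partial\Omega$. We define, on all of $\R^n$,
\[
V(x)=\min_{p\in\partial\Omega}\frac12\big(1-|x-c_p|^2\big),
\]
so that $V+\frac12|x|^2$ is concave. Let $\delta$ be the signed distance to $\partial\Omega$, positive in $\Omega$. The inclusion $\Omega\subset B(c_p,1)$ gives $|x-c_p|\leq1-\delta(x)$, with equality if $p$ is a boundary point closest to $x$. Hence $V=\delta-\frac12\delta^2$, which is the weight used in \cite{XX}. It is admissible on $\Omega$ and smooth near $\partial\Omega$. On $\partial\Omega$, we have $V=0$, $\nabla V=-\nu$ and $\rho_V=1$.

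\step{Step 2: a strict inequality.}
We claim that for every $r\geq0$ and every $S\in\DD_r$ which is orthogonal to the constant fields and satisfies $\|S\|_r\neq0$, we have
\begin{equation}\label{strict}
\|\nabla S\|_{r+1}>\|S\|_r.
\end{equation}
Suppose that this fails for some $S$. With $Y$ and $T$ from Proposition \ref{propKey}, we have
\[
\|S\|_r^2=\langle Y,\nabla S\rangle_{r+1}\leq\|Y\|_{r+1}\|\nabla S\|_{r+1}\leq\|S\|_r^2.
\]
It follows that $\|Y\|_{r+1}=\|\nabla S\|_{r+1}=\|S\|_r$, that $Y=\nabla S=T$ and, by \eqref{key1}, that $\nabla T=0$. Thus $S$ is affine and not constant. One of its components in an orthonormal basis of $\HH_r$ is a function $f(x)=\langle x,e\rangle+\beta$ with $e\neq0$, and \eqref{key2} gives
\[
\int_\Omega F_{r+1}\partial_e\phi\,dx=\langle f,\phi\rangle_r\qquad\text{for all }\phi\in C^\infty(\overline\Omega).
\]
If $r=0$, this says that $\langle\nu,e\rangle=f$ on $\partial\Omega$. If $r\geq1$, it implies that $-\partial_eV=f$ in $\Omega$ near $\partial\Omega$, so again $\langle\nu,e\rangle=f$ on $\partial\Omega$. After a translation, $\Omega$ satisfies
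\[
\langle\nu(p),e\rangle=\langle p,e\rangle\qquad\text{for all }p\in\partial\Omega.
\]

The support function $h(\xi)=\max_{x\in\overline\Omega}\langle x,\xi\rangle$ is smooth on $\R^n\setminus\{0\}$, and $\nabla h(\xi)$ is the boundary point with normal $\xi/|\xi|$. Hence $w(\xi)=h(\xi)-|\xi|$ satisfies $\partial_ew=0$ on $\R^n\setminus\{0\}$. Being continuous, $w$ is constant on every line parallel to $e$, and $w(e)=w(0)=0$. By homogeneity,
\[
w(\xi)=\frac{w(e+s\xi)-w(e)}s\qquad\text{for all }s>0.
\]
Letting $s\to0$, we see that $w$ is linear. This means that $\Omega$ is a unit ball, which we have excluded. The claim is proved.

\step{Step 3: the Steklov eigenvalues.}
Let $m=\sigma_k(\B)$. We set $E=E_1(m-1)$ if $m\geq2$ and $E=\{0\}$ if $m=1$. By \eqref{strict}, we have $N_r(1)=d_r$ for all $r\geq1$. For $m\geq2$, we apply \eqref{ladder} $m-2$ times and then use $N_{m-1}(1)=d_{m-1}$. In all cases, we obtain
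\[
1+\dim E\leq k_m\leq k.
\]
Hence every $(k+1)$-dimensional space of harmonic functions in $C^\infty(\overline\Omega)$ contains a function $u\neq0$ such that
\begin{equation}\label{cond}
\int_{\partial\Omega}u\,dA=0\qquad\text{and}\qquad\nabla u\perp E.
\end{equation}
Such a function satisfies
\begin{equation}\label{two}
\|\nabla u\|_1^2>m\|u\|_0^2\qquad\text{and}\qquad\|\nabla^2u\|_2^2\geq(m-1)\|\nabla u\|_1^2.
\end{equation}
For $m\geq2$, these inequalities follow from \eqref{gap} and from \eqref{spec} applied to $\nabla u\in\DD_1$. For $m=1$, the first one is \eqref{strict} and the second one is trivial. Taking $u$ in the span of the Steklov eigenfunctions of $\sigma_0,\dots,\sigma_k$, we get $\sigma_k(\Omega)>m$.

\step{Step 4: the Laplace eigenvalues of the boundary.}
We use an integration by parts from \cite{XX}. If $u\in C^\infty(\overline\Omega)$ is harmonic, the matrix $\Theta=|\nabla u|^2I-\nabla u\otimes\nabla u$ is non-negative, has trace $(n-1)|\nabla u|^2$, and satisfies $\sum_{i,j}\partial_i\partial_j\Theta_{ij}=|\nabla^2u|^2$. For a mollification $V_\epsilon$ of $V$, we thus have
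\[
\int_\Omega V_\epsilon|\nabla^2u|^2=\int_\Omega\langle\nabla^2V_\epsilon,\Theta\rangle+\int_{\partial\Omega}\big(V_\epsilon\langle\dv\Theta,\nu\rangle-\Theta(\nabla V_\epsilon,\nu)\big)\,dA.
\]
Here $\nabla^2V_\epsilon\leq-I$, while $V_\epsilon\to0$ and $\nabla V_\epsilon\to-\nu$ uniformly on $\partial\Omega$. As $\Theta(\nu,\nu)$ is the squared norm of the tangential gradient $\nabla_{\partial\Omega}u$, we obtain in the limit
\[
\int_{\partial\Omega}|\nabla_{\partial\Omega}u|^2dA\geq(n-1)\|\nabla u\|_1^2+\|\nabla^2u\|_2^2.
\]
We now take $u\neq0$ satisfying \eqref{cond} in the span of the harmonic extensions of the eigenfunctions of $\lambda_0(\partial\Omega),\dots,\lambda_k(\partial\Omega)$. By \eqref{two},
\[
\lambda_k(\partial\Omega)\|u\|_0^2\geq(m+n-2)\|\nabla u\|_1^2>m(m+n-2)\|u\|_0^2.\qedhere
\]
\end{proof}

The next two examples show the role of the hypotheses.

\begin{exe}\label{exStad}
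Let $\Omega_\ell$ be the convex hull of the unit balls centered at $\pm\ell e_n$, where $\ell>0$, and let $\Sigma$ be the union of the two open hemispheres in its boundary. The principal curvatures are equal to $1$ on $\Sigma$, but the test function $x_n$ gives
\[
\sigma_1^N(\Omega_\ell,\Sigma)\leq\frac{|\Omega_\ell|}{\ell^2|\Sp^{n-1}|},
\]
which tends to zero as $\ell\to\infty$. So Theorem \ref{thmB} is false with the smallest principal curvature in place of $\ke$.

At a point $p=\ell e_n+\nu$ of the upper hemisphere, the ball $B(p-R\nu,R)$ contains $\Omega_\ell$ if and only if $|2\ell e_n-(R-1)\nu|\leq R-1$, that is $R\geq1+\ell/\nu_n$. Hence $\ke=\nu_n/x_n$ on $\Sigma$, and $\ke=\nu_n=0$ on the rest of the boundary. The function $u=x_n$ satisfies $\partial_\nu u=\ke u$, so $\sigma_1(\Omega_\ell,\ke)=1$. Theorem \ref{thmB} is therefore an equality for $k=1$ and every $\ell$.
\end{exe}

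\begin{exe}
Let $\Omega$ be the intersection of the unit balls centered at $\pm\ell e_n$, where $0<\ell<1$. We have $\ke\geq1$, and $x_1,\dots,x_{n-1}$ are Steklov eigenfunctions with eigenvalue $1$. Hence $\sigma_k(\Omega)=\sigma_k(\B)$ for $k\leq n-1$. The characterization of equality in Theorem \ref{thmA} does not extend to domains with corners.
\end{exe}

\subsection{Geometric bounds on the Steklov eigenvalues of a surface with convex boundary}

On a surface, a conformal change of the metric which is trivial on the boundary preserves the Steklov spectrum. We use this to make the metric flat, and we estimate how much boundary curvature is lost.

We need the comparison theorem for the distance $\delta$ to the boundary \cite{Kasue1,Kasue2}. It says that if $K\geq-\alpha^2$ and $k_g\geq\alpha\coth(\alpha R_0)$, with $\alpha,R_0>0$, then $\delta\leq R_0$ and, for every $R>R_0$,
\begin{equation}\label{lapcomp}
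\Delta\delta\leq-\alpha\coth(\alpha(R-\delta))
\end{equation}
in the sense of distributions in the interior of $M$.

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $\kappa_0=\sqrt{\kappa^2-\alpha^2}$. Let $\varphi$ and $w$ be the functions which vanish on $\partial M$ and satisfy $\Delta\varphi=K$ and $\Delta w=-\alpha^2$. The metric $\tilde g=e^{2\varphi}g$ is flat and has the same Steklov spectrum as $g$. Its boundary curvature is $\tilde k=k_g+\partial_\nu\varphi$.

\step{Step 1: $\tilde k\geq\kappa_0$.}
The function $\varphi-w$ is subharmonic and vanishes on $\partial M$, so $\partial_\nu\varphi\geq\partial_\nu w$. It remains to see that $\partial_\nu w\geq\kappa_0-\kappa$, which is trivial if $\alpha=0$. If $\alpha>0$, we write $\kappa=\alpha\coth(\alpha R_0)$, we take $R>R_0$ and we set
\[
\psi(s)=2\log\cosh\frac{\alpha R}2-2\log\cosh\frac{\alpha(R-s)}2.
\]
On $[0,R)$, we have $\psi'>0$ and $\psi''-\alpha\coth(\alpha(R-s))\psi'=-\alpha^2$. By \eqref{lapcomp}, $\Delta(\psi\circ\delta)\leq-\alpha^2$. Since $\psi(0)=0$, the maximum principle gives $w\leq\psi\circ\delta$, and hence $\partial_\nu w\geq-\psi'(0)=-\alpha\tanh(\alpha R/2)$. As $R\to R_0$, this bound tends to $\kappa_0-\kappa$.

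\step{Step 2: $(M,\tilde g)$ is a convex plane domain.}
By the Gauss--Bonnet formula, $2\pi\chi(M)=\int_{\partial M}\tilde k>0$. So $M$ is a disk and $\int_{\partial M}\tilde k=2\pi$. The developing map is an isometric immersion of $(M,\tilde g)$ into $\R^2$. It sends $\partial M$ to a closed curve with positive curvature and total curvature $2\pi$, which is therefore simple and convex. The number of preimages of a point outside this curve equals its winding number, so the developing map is an isometry onto the convex region bounded by the curve. Theorem \ref{thmA} now gives $\sigma_k(M)\geq\kappa_0\lceil k/2\rceil$.

\step{Step 3: the case of equality.}
The model disk is rotationally symmetric and its boundary has length $2\pi/\kappa_0$, so it gives equality for all $k$. Conversely, if equality holds for some $k\geq1$, Theorem \ref{thmA} shows that $(M,\tilde g)$ is a round disk of radius $1/\kappa_0$. The inequalities of Step 1 are then equalities, so $k_g=\kappa$ and $\partial_\nu\varphi=\partial_\nu w$. The second identity gives $\int_M(K+\alpha^2)=0$, that is $K=-\alpha^2$. The developing map of $(M,g)$ into the plane of curvature $-\alpha^2$ sends $\partial M$, whose length is $2\pi/\kappa_0$, exactly once around a circle of curvature $\kappa$. As in Step 2, it is an isometry onto the disk bounded by this circle.
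\end{proof}

\begin{remark}
We do not know whether Theorem \ref{thmA} holds for manifolds of dimension $n\geq3$ with non-negative sectional curvature, as it does for $\sigma_1$ by \cite{XX}. The proof of Proposition \ref{propKey} uses flatness through the symmetry of $\nabla^2Z^t$. By \cite{GH,SWW}, non-negative Ricci curvature is not sufficient.
\end{remark}

\end{document}
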